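# An effective bound for the cyclicity of pseudo-Abelian integrals at a center

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=\prod P_i^{\lambda_i}$ be a Darboux first integral with a Morse critical point, and let $I$ be the integral of a rational one-form over the cycle vanishing at this point. We bound the multiplicity and the cyclicity of $I$ at the critical value by effective functions of the degrees alone. The curves $P_i=0$ and the complex exponents $\lambda_i$ are arbitrary.

## 1. Statement of the result

Let $P_1,\dots,P_k\in\mathbb C[x,y]$ be non-constant polynomials with $\sum\deg P_i\le n$, and let $\lambda_1,\dots,\lambda_k\in\mathbb C$. Put
$$H=\prod P_i^{\lambda_i},\qquad Q=\prod P_i,\qquad \alpha=\frac{dH}{H}.$$
Suppose that $H$ has a Morse critical point $o$ with $Q(o)\neq0$. Let $\tau=\log (H/H(o))$, and let $\gamma(t)\subset\{\tau=t\}$ be the cycle vanishing at $o$. We study the *pseudo-Abelian integrals*
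$$I(t)=\int_{\gamma(t)}\omega,\qquad \omega=\frac{\omega_0}{Q^l},$$
where $\omega_0$ is a polynomial one-form and $\deg\omega_0,\ l\le m$. Exponents equal to zero are allowed, so every rational form regular at $o$ occurs. For $l=1$, the integral $I$ is the first Poincaré–Pontryagin function of the deformation $Q\alpha+\varepsilon\omega_0=0$.

**Definition 1.** The *cyclicity* of $(H,\omega)$ at $o$ is the least integer $N$ with the following property. There is $r>0$ such that, after any sufficiently small change of the $P_i$, the $\lambda_i$ and $\omega_0$ within their degree bounds, the integral either vanishes identically or has at most $N$ zeros in $|t|<r$, counted with multiplicity.

Write $\exp_j$ for the $j$-th iterate of $x\mapsto2^x$. We prove two theorems.

**Theorem 1.** *There is an effective absolute constant $c$ such that, if $I\not\equiv0$, then*
$$\operatorname{ord}_{t=0}I\le\exp_{c(n+m)^2}(1).$$

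**Theorem 2.** *The cyclicity of $(H,\omega)$ at $o$ is bounded by a primitive recursive function of $n$ and $m$.*

For fixed $H$ and $m$ the integrals span a finite-dimensional space. Compactness of its unit sphere and the Poincaré–Pontryagin theorem give the first part of the next statement. The second part follows from formula (1) below.

**Corollary.** *A non-degenerate center $o$ of a real Darboux system has a neighborhood, depending only on $H$ and $m$, with the following property. For every deformation of degree $m$ with $I\not\equiv0$, the number of limit cycles born from the ovals in this neighborhood is at most $\exp_{c(n+m)^2}(1)$.*

*Moreover, the tangential center problem for Darboux systems is algorithmically solvable: the condition $I\equiv0$ is equivalent to a finite system of polynomial equations which can be computed from the degrees.*

These results give a constructive solution of the local infinitesimal Hilbert problem at Darboux centers. In the Hamiltonian case, Varchenko [19] and Khovanskii [8] proved that the number of zeros is uniformly bounded. Mardešić [10] estimated the multiplicity for generic Hamiltonians. Binyamini, Novikov and Yakovenko [1] found a double exponential bound for the number of zeros, and Dong, Liu and Sun [6] recently found a polynomial one. These estimates use a Picard–Fuchs system of bounded rank. For rational $\lambda_i$ this rank grows with the heights of the exponents, and for irrational $\lambda_i$ no such system is available.

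In the Darboux case, local uniform boundedness was proved under genericity assumptions by Novikov [11] and by Bobieński and Mardešić [2]; see also [3]. The uniform bound for limit cycles announced in [13] is existential as well. At a center, the existence of a bound follows from the Hilbert basis theorem. To our knowledge, no computable bound in terms of the degrees was known there, even for the multiplicity. Our theorems are local: they do not estimate the number of zeros on a whole period annulus.

The proof is arithmetic. Suppose that the exponents reduce modulo a prime $p$ to elements of $\mathbb F_p$. By the box principle they are then proportional, modulo $p$, to integers of size $q\le2p^{1-1/n}$. So the reduced foliation has a rational first integral of degree much smaller than $p$.

For such a first integral we prove a gap theorem: the order of a period is either at most $Cq$ or at least $p/C$. Consequently, if the first $N$ Taylor coefficients vanish, the next one vanishes modulo many primes between $CN$ and $(N/C)^{1+1/n}$. Its logarithmic height is only $O(N\log N)$, so it is zero when $N$ is large. An induction on dimension makes the bound uniform.

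The gap theorem combines a Wronskian estimate, in the spirit of [10], with Katz's computation of the exponents of a Gauss–Manin connection [7]. Playing divisibility by many primes against a height is a familiar device, see for instance [5]. For the induction on dimension compare [12].

Section 2 translates Theorems 1 and 2 into a statement about the Bautin ideal, Theorem 3. Section 3 states the gap theorem, Theorem 4, and reduces to integer exponents. We prove the gap theorem in Section 4 and return to characteristic zero in Section 5. The logical order is
$$\text{Theorem 4}\Rightarrow\text{Proposition 1}\Rightarrow\text{Proposition 2}\Rightarrow\text{Theorem 3}\Rightarrow\text{Theorems 1 and 2}.$$

A number is *bounded in terms of $X$* if it is at most $\exp_c(X)$ for an effective absolute constant $c$. The letter $C$ denotes such numbers, and its value may change from line to line.

## 2. Cyclicity and the Bautin ideal

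Move $o$ to the origin, rescale so that $P_i(0)=1$, and choose linear coordinates in which $\tau=xy+O(3)$. Then
$$d\omega=\eta=\frac{G\,dx\wedge dy}{Q^{l+1}},\qquad \deg G\le n+m.$$
Fix $k$, $l$ and bounds $n_i$ for $\deg P_i$ with $\sum n_i\le n$. Let $a=(a_1,\dots,a_\rho)$ consist of the $\lambda_i$, the non-constant coefficients of the $P_i$, and the coefficients of $G$. Thus $\rho=O((n+m)^2)$. The condition $\tau=xy+O(3)$ is a system of five polynomial equations over $\mathbb Z[1/2]$. They define a scheme $\mathcal A$.

We use a formal residue, which makes sense over any commutative ring. Let $f=\kappa xy+O(3)$ with $\kappa$ invertible. The powers of $f^{-1}=(\kappa xy)^{-1}(1+\cdots)^{-1}$ are series of homogeneous Laurent polynomials of increasing degrees. For a two-form with such a coefficient, let $\operatorname{Res}$ be the coefficient of $dx\wedge dy/xy$.

The residue vanishes on exact forms and on regular forms. For regular $\xi$, the element $\operatorname{Res}(\xi/f^{j+1})$ depends only on the $(2j+2)$-jets of $\xi$ and $f$.

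Set $c_j=\operatorname{Res}(\eta/\tau^{j+1})$. Explicitly,
$$c_j=\sum_{i=0}^{2j}(-1)^i\binom{j+i}{i}\,[(xy)^{j+i}]\ \frac{G\,(\tau-xy)^i}{Q^{l+1}},\tag{1}$$
where the square brackets extract a coefficient. We regard $c_j$ as a polynomial in $a$, reading $\tau-xy$ as the sum of the terms of $\tau$ of degree at least three.

**Lemma 1.** *For a suitable orientation, $I'(t)=2\pi i\sum_jc_jt^j$. The polynomial $(6j)!\,c_j$ has integer coefficients and degree at most $8j+1$. The sum of the absolute values of the coefficients of $c_j$ is at most $C^{j+1}$, with $C$ bounded in terms of $n+m$.*

*Proof.* The number $c_j$ is $(2\pi i)^{-2}$ times the integral of $\eta/\tau^{j+1}$ over a small torus $|x|=|y|=r$. In Morse coordinates tangent to the identity, $\tau=XY$, it is therefore the coefficient of $(XY)^j\,dX\wedge dY$ in $\eta$. The first claim now follows from $I'(t)=\int_{\gamma(t)}\eta/d\tau$.

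A term of (1) contains Taylor coefficients of $\tau$ of degrees $d_1,\dots,d_i\ge3$ and one coefficient of $G/Q^{l+1}$ of degree $d'$, where $d'+\sum(d_\nu-2)=2j$. A coefficient of $\tau$ of degree $d\ge 3$ has denominator dividing $(3(d-2))!$, and its degree in $a$ is at most $d+1\le4(d-2)$. This gives the second claim.

For the third, replace the parameters by $1$ and all signs by $+$. Then apply Cauchy's inequalities to the resulting majorant series. $\square$

Let $\mathcal I_N\subset\mathbb Q[a]$ be generated by the equations of $\mathcal A$ and by $c_0,\dots,c_{N-1}$. The union $\mathcal I_\infty$ is the *Bautin ideal*.

**Theorem 3.**

1. *The ideals $\mathcal I_N$ and $\mathcal I_\infty$ have the same complex zeros for some $N\le\exp_{c(n+m)^2}(1)$.*
2. *We have $\mathcal I_B=\mathcal I_\infty$ for a primitive recursive function $B=B(n,m)$.*

Since $I(0)=0$, the first part implies Theorem 1.

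The second part implies Theorem 2 by Bautin's argument [14], which we recall. The normalization above can be chosen holomorphic near a given pair $(H,\omega)$. By Krull's intersection theorem,
$$\frac{I(t)}{2\pi i}=\sum_{j<B}c_j\Big(\frac{t^{j+1}}{j+1}+t^{B+1}u_j\Big),$$
with $u_j$ holomorphic in $t$ and in the parameters.

Take a sequence of parameters converging to the given ones, with $I\not\equiv0$. After division by $\max_{j<B}|c_j|$, a subsequence of the integrals converges to a function of order at most $B$ at $t=0$. By Hurwitz's theorem the cyclicity is at most $B$.

## 3. Reduction to the case of integer exponents

Let $\mathbb K$ be an algebraically closed field of odd characteristic $p$. Let $P_1,\dots,P_k\in\mathbb K[x,y]$ satisfy $P_i(0)=1$, $k\le n$ and $\sum\deg P_i\le n$. Let $\nu_i$ be integers with $|\nu_i|\le q$, and suppose that
$$H=\prod P_i^{\nu_i}=1+\kappa xy+O(3),\qquad\kappa\neq0.$$
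Let $h$ be the coordinate on the target of $H$. Put $\zeta=h-1$ and $\theta=h\,d/dh$.

The *period* of a two-form $\xi$ regular at the origin is
$$J_\xi=h\sum_{j\ge0}\zeta^j\operatorname{Res}\frac{\xi}{(H-1)^{j+1}}\ \in\mathbb K[[\zeta]].$$
Since regular and exact forms have zero residue,
$$J_{H\xi}=hJ_\xi,\qquad J_{d\beta}=\theta J_{\alpha\wedge\beta}\tag{2}$$
for every one-form $\beta$ regular at the origin.

Variation of the exponents produces logarithms. Put
$$\operatorname{Log}P=\sum_{i=1}^{p-1}(-1)^{i-1}\frac{(P-1)^i}{i}.$$
Call $\xi$ a *form of degree at most $d$* if it is a linear combination of forms
$$z_1^{e_1}\cdots z_k^{e_k}\,\frac{G\,dx\wedge dy}{Q^e},\qquad \sum e_i,\ e,\ \deg G\le d.$$
Its period is defined by substituting $z_i=\operatorname{Log}P_i$.

**Theorem 4 (gap theorem).** *Let $\xi_0,\dots,\xi_d$ be forms of degree at most $d$, and let $N\le\infty$ be the order in $\zeta$ of*
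$$J=\sum_{j=0}^d(-\theta)^jJ_{\xi_j}.$$
*Then $N\le Cq$ or $N\ge p/C$, where $C$ is bounded in terms of $n+d$.*

The linear dependence on $q$ is what makes the following consequence non-empty.

**Proposition 1.** *Let $R$ be a local $\mathbb K$-algebra of dimension at most $\ell$. Let $a\in\mathcal A(R)$, and suppose that the residue classes of the $\lambda_i$ lie in $\mathbb F_p$. There is $C$, bounded in terms of $n+m+\ell$, with the following property. If*
$$CN<p\le(N/C)^{1+1/n}\tag{3}$$
*and $c_0(a)=\dots=c_{N-1}(a)=0$, then $c_N(a)=0$.*

*Proof.* Bars denote residue classes in $\mathbb K\subset R$. Divide $(\mathbb R/\mathbb Z)^k$ into $(\lceil p^{1/k}\rceil-1)^k<p$ equal boxes. Two of the $p$ multiples of $\bar\lambda/p$ lie in the same box. Hence there are $\kappa\in\mathbb F_p^*$ and integers $\nu_i\equiv\kappa\bar\lambda_i$ with
$$|\nu_i|\le q:=2p^{1-1/n}.$$

Put $H=\prod\bar P_i^{\nu_i}$ and $\bar\tau=\sum\bar\lambda_i\operatorname{Log}\bar P_i$. Modulo terms of degree at least $p$, we have $H=e^{\kappa\bar\tau}$ and $\tau=\bar\tau+\delta$, where
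$$\delta=\sum(\lambda_i-\bar\lambda_i)\operatorname{Log}\bar P_i+\sum\lambda_i\operatorname{Log}(P_i/\bar P_i).$$
The coefficients of $\delta$ lie in the maximal ideal of $R$, so $\delta^\ell=0$.

Suppose that $c_N(a)\ne0$, and choose a linear functional $\chi:R\to\mathbb K$ which does not vanish on it. Both $\operatorname{Log}(P_i/\bar P_i)$ and $1/Q$ have finite expansions in the nilpotent differences $P_i-\bar P_i$. Therefore the forms $\xi_j=\chi(\delta^j\eta/j!)$ have degree bounded in terms of $n+m+\ell$.

Expanding $\tau^{-i-1}$ in powers of $\delta$ gives
$$\sum_{i\le N}\chi(c_i)\,t^i\equiv\sum_{j<\ell}\Big(-\frac d{dt}\Big)^j\sum_it^i\operatorname{Res}\frac{\xi_j}{\bar\tau^{i+1}}\pmod{t^{N+1}}.\tag{4}$$

Substitute $h=e^{\kappa t}$, truncated, so that $d/dt=\kappa\theta$. We claim that the inner sum in (4) equals $\kappa J_{\xi_j}$ modulo $t^{N+\ell+1}$. In characteristic zero this holds because
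$$\frac{h}{H-h}-\frac1{\kappa(\bar\tau-t)}$$
is a power series in $\bar\tau$ and $t$, and so contributes no residue. The truncated identity is polynomial in $\kappa^{\pm1}$ and in the jets of $\bar\tau$ and $\xi_j$. Its denominators involve only primes at most $2(N+\ell)+2<p$. Thus it holds over $\mathbb K$.

It follows that $\sum_j(-\theta)^jJ_{\kappa^{j+1}\xi_j}$ has order exactly $N$. But (3) gives $Cq/2\le N<p/C$. For $C$ large enough this contradicts Theorem 4. $\square$

## 4. The gap theorem

In this section the constants $C$ are bounded in terms of $n+d$, and we may take $d\ge1$. We argue by contradiction and suppose that
$$C_*q<N<p/C_*,\tag{5}$$
where $C_*$ is large compared with all the constants met below. In particular $p>Cq$.

### 4.1 A model of the pencil

Let $\Gamma\subset\mathbb P^2$ be the sum of the divisor $Q=0$ and the line at infinity.

**Lemma 2.** *There is a composition of point blow-ups $\pi:S\to\mathbb P^2$, which is an isomorphism over the origin $o$, with the following properties. Put $D=\pi^{-1}(\Gamma)_{\rm red}$ and $E=(d+3)\pi^*\Gamma$.*

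*(a) The function $H$ defines a morphism $f:S\to\mathbb P^1$. Let $F=f^*(1)$. The divisors $D$ and $D'=(D+F)_{\rm red}$ have normal crossings, which are simple except possibly at $o$. Each component of $F$ has multiplicity at most $C$ in $F$ and in $E$.*

*(b) The zeros of $\alpha\in H^0(S,\Omega^1(\log D))$ lie in finitely many fibers of $f$.*

*(c) We have $h^i(S,\Omega^j(\log D)(E))\le C$ for all $i,j$. The sections of $\Omega^2(\log D)(E)$ on the generic fiber form a space of dimension at most $Cq$.*

*Proof.* We use the classical fact that the number of blow-ups needed to give a reduced curve simple normal crossings is bounded linearly in the sum of its $\delta$-invariants.

*Step 1.* Resolve $\Gamma$ by $O(n^2)$ blow-ups, obtaining $(S_1,D_1)$. The surface $S_1$ is covered by at most $C$ affine planes. In each of them the coefficients of $\alpha=\sum\nu_i\,dP_i/P_i$ are rational functions of degree at most $C$, independently of $q$. The orders of $H$ and of $H-1$ along any curve of $S_1$ have absolute value at most $Cq<p$.

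At a zero of the logarithmic form $\alpha$ all residues vanish, so $H$ is a unit there. A curve of zeros is either a component of $D_1$ or the transform of a plane curve of degree at most $n$. On such a curve $H$ has zero differential and degree at most $Cq<p$, so it is constant.

*Step 2.* Let $T$ be the reduced union of $D_1$ and the zero divisor of $H-1$. Consider the singular points of $T$ at which $\alpha=0$ and $H=1$. We claim that their $\delta$-invariants have sum at most $C$.

At such a point write $H-1=\text{unit}\cdot\prod u_j^{m_j}$, with distinct irreducible $u_j$ and $0<m_j<p$. Put $u=\prod u_j$. The order of $\alpha$ along $u_j=0$, as an ordinary form, is $m_j-1$. Hence $m_j\le C$.

The regular form $u\,dH/(H-1)$ coincides with $m_j\,du$ at the points of $u_j=0$. Together with Step 1, this shows that it has no curve of zeros through our point. So, up to a unit, it is $\alpha$ with its divisor of zeros removed.

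The partial derivatives of $u$ lie in the conductor of the curve $u=0$. The conductor is an ideal of the normalization, so it also contains the coefficients of our form. Its colength is the $\delta$-invariant. Hence the $\delta$-invariant of $u=0$ is at most the intersection multiplicity of these two coefficients. By Bézout's theorem these multiplicities have sum at most $C$.

It remains to count intersections with a component $Y\subset D_1$ which passes through the point and on which $H\not\equiv1$. The restriction $H|_Y$ has degree less than $p$. So the local intersection number of $Y$ with $u=0$ is at most
$$\operatorname{ord}(H-1)|_Y=1+\operatorname{ord}\alpha|_Y.$$
Our point is a corner of $D_1$ or a zero of $\alpha|_Y$, so these numbers also have sum at most $C$. This proves the claim.

Resolve all these points except $o$, which is already a node. This takes at most $C$ blow-ups and produces a surface $S_2$. The new curves lie over $h=1$. Each blow-up multiplies the largest multiplicity by at most $C$, so all multiplicities in (a) remain bounded in terms of $n+d$.

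*Step 3.* The indeterminacy points of $H$ on $S_2$ are corners of the boundary at which $H=\text{unit}\cdot x^ay^{-b}$ with $a,b>0$. There $\alpha\neq0$. Remove these points by blowing up corners, following Euclid's algorithm, and call the result $S$.

Under these blow-ups $\Omega^1(\log D)$ and $\mathcal O(E)$ pull back isomorphically. Thus $\alpha$ acquires no new zeros, which proves (b). At a point of $F$ where $\alpha\ne0$, the fiber is smooth and transversal to $D$, and the point is not a corner. This completes (a).

The cohomology in (c) is unchanged by Step 3, so we compute it on $S_2$. There the number of boundary components, their genera and intersection numbers, and the coefficients of $E$ are all at most $C$. By the residue sequences, $\Omega^j(\log D)(E)/\Omega^j$ is a successive extension of at most $C$ line bundles on boundary components. Their degrees have absolute value at most $C$. Also $h^i(S_2,\Omega^j)\le C$. This gives the first bound in (c).

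The fiber class of $S$ projects to the class of the polar divisor of $H$ on $S_2$, whose coefficients are at most $Cq$. Hence $\Omega^2(\log D)(E)$ has degree at most $Cq$ on the generic fiber. That fiber is an integral curve over $\mathbb K(h)$. It has $h^0(\mathcal O)\le nq$, because $H$ has degree at most $nq$ on a line. The second bound follows. $\square$

### 4.2 The Gauss–Manin module

Put
$$\mathcal E^i=\Omega^i_S(\log D)(E)\otimes\mathbb K[z_1,\dots,z_k]_{\le d}.$$
With the rule $dz_i=dP_i/P_i$ this is a complex. The forms $\xi_j$ are global sections of $\mathcal E^2$.

Let $\mathcal D=\bigoplus_j\mathcal O\,s^j$ be the sheaf of rings on $\mathbb P^1$ defined by $s\varphi-\varphi s=\theta\varphi$. Consider the complex of right $\mathcal D$-modules
$$\mathcal C^\bullet=\mathcal E^\bullet\otimes_{f^{-1}\mathcal O}f^{-1}\mathcal D,\qquad \partial(\xi\otimes P)=d\xi\otimes P+\alpha\wedge\xi\otimes sP.$$
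Filter it by the subcomplexes $\mathcal C^i_j=\mathcal E^i\otimes\mathcal D_{\le j+i-2}$.

For $j\ge2$ the $j$-th graded piece is the Koszul complex
$$\mathcal E^0\xrightarrow{\alpha\wedge}\mathcal E^1\xrightarrow{\alpha\wedge}\mathcal E^2.$$
For $j=1$ it consists of the last two terms, and for $j=0$ of the last one. In particular the sheaves $\mathcal V_j=R^2f_*\mathcal C_j^\bullet$ are coherent for the right action of $\mathcal O$.

Let $M$ be the generic stalk of $R^2f_*\mathcal C^\bullet$. By Lemma 2(b) the Koszul complex is exact on the generic fiber. So $M$ is also the generic stalk of $\mathcal V_j$ for each $j\ge1$. We regard $V_j=\mathcal V_j/\text{torsion}$, for $j\ge1$, as an increasing sequence of subsheaves of $M$.

**Lemma 3.** *We have $\dim_{\mathbb K(h)}M\le Cq$. Both $h^0(V_j)$ and the length of the torsion of $\mathcal V_j$ are at most $C(j+1)$.*

*Proof.* On the generic fiber, the graded pieces of $\mathcal C_1^\bullet$ are quasi-isomorphic to $\mathcal E^2[-2]$ and $\mathcal E^0[-1]$. Hence $\dim M\le h^0(\mathcal E^2)+h^1(\mathcal E^0)$, both terms being computed on that fiber. By Serre duality the second term does not exceed the first. Now apply Lemma 2(c).

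The base is a curve, so the Leray spectral sequence shows that $\mathbb H^2(S,\mathcal C_j^\bullet)\to H^0(\mathcal V_j)$ is surjective. Each of the $j+1$ graded pieces contributes at most $C$ to the dimension of the source, again by Lemma 2(c). Finally, $h^0(\mathcal V_j)$ is the sum of $h^0(V_j)$ and the length of the torsion. $\square$

Let $v\in H^0(V_d)$ be the class of $\sum_j\xi_j\otimes s^j$.

### 4.3 The exponents at the critical value

Let $\mathcal O_1$ be the local ring of $\mathbb P^1$ at $h=1$, and put $\sigma=(\zeta/h)s$. The next lemma is a form of the monodromy theorem. The contraction used in its proof follows [7].

**Lemma 4.** *There is an $\mathcal O_1$-submodule $L$ of the stalk of $V_1$ at $h=1$ such that*
$$v\zeta^{d+1}\in L,\qquad L\sigma\subset L,\qquad L\,b(\sigma)\subset L\zeta .$$
*Here $b(\sigma)$ is a product of factors $a\sigma-e$, with integers $1\le a\le C$ and $|e|\le C$.*

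*Proof.* Work over a small Zariski neighborhood of $h=1$. Put
$$\mathcal E'^i=\Omega^i(\log D')(E-F)\otimes\mathbb K[z]_{\le d},\qquad \mathcal D'=\bigoplus_j\mathcal O\sigma^j.$$
Then $\zeta\mathcal E^i\subset\mathcal E'^i\subset\mathcal E^i$ and $\mathcal D'\zeta=\zeta\mathcal D'$.

The sheaves $\mathcal C'^\bullet=\mathcal E'^\bullet\otimes\mathcal D'$ form a subcomplex of $\mathcal C^\bullet$, which coincides with it away from $F$. Its differential is given by the previous formula with $\alpha$ and $s$ replaced by $d\zeta/\zeta$ and $\sigma$. Let $L$ be the image in $M$ of the stalk of $R^2f_*\mathcal C'^\bullet$ at $h=1$.

Clearly $L\sigma\subset L$. Also $v\zeta^{d+1}\in L$, because $s^j\zeta^j\in\mathcal D'$.

The multiplicities of $F$ are prime to $p$, so $d\zeta/\zeta$ has no zeros as a section of $\Omega^1(\log D')$. Its Koszul complex is therefore exact. Thus the analogous filtration of $\mathcal C'^\bullet$ satisfies $R^2f_*\mathcal C'^\bullet=R^2f_*\mathcal C'^\bullet_1$. Since $\mathcal C'^\bullet_1\subset\mathcal C^\bullet_1$, the module $L$ lies in the stalk of $V_1$.

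By the long exact sequence for multiplication by $\zeta$, it remains to find $b(\sigma)$ annihilating the hypercohomology of $\mathcal C'^\bullet/\mathcal C'^\bullet\zeta$. For this purpose we may blow up the node $o$. The logarithmic forms pull back isomorphically, so the hypercohomology does not change. Now all components of $F$ are smooth.

Filter the quotient by the twists $\mathcal E'^\bullet(-F')$, where $F'$ increases from $0$ to $F$ one component at a time. Refine this filtration by the degree in $z$. Each graded piece is a sum of complexes
$$\Big(\Omega^\bullet(\log D')(E-F-F')|_Y\otimes\mathbb K[\sigma],\ \ d+\sigma\frac{d\zeta}{\zeta}\wedge\Big),$$
where $Y$ is a component of $F$.

Let $a$ be the multiplicity of $Y$ in $F$, and $e$ its coefficient in $E-F-F'$. If $y$ is a local equation of $Y$, the restriction of $y\partial_y$ to $Y$ is a well-defined global section of $T_S(-\log D')|_Y$. Let $\iota$ be contraction with this section. Cartan's formula gives
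$$\partial\iota+\iota\partial=a\sigma-e.$$
So $a\sigma-e$ annihilates the hypercohomology of this piece. Take for $b$ the product of these factors over all the pieces. The bounds on $a$ and $e$ come from Lemma 2(a). $\square$

### 4.4 Proof of Theorem 4

Let $W\subset M$ be the $\mathbb K(h)$-span of $v,vs,vs^2,\dots$, and let $r\le Cq$ be its dimension. Then $v,\dots,vs^{r-1}$ is a basis of $W$. These vectors are global sections of $V=V_{d+r+1}$.

They generate a trivial bundle $\Lambda\cong\mathcal O^r$ of finite colength in $W\cap V$. Since $H^1(\Lambda)=0$, Lemma 3 gives the Wronskian estimate
$$\operatorname{length}\big((W\cap V)/\Lambda\big)\le h^0(V)\le Cq.\tag{6}$$

Next we define the period map on $V$. Let $P\mapsto P^*$ be the anti-homomorphism which fixes functions and sends $s$ to $-\theta$. On the stalk of $\mathcal C^2$ at $o$, put
$$\Phi(\xi\otimes P)=P^*J_\xi\in\mathbb K[[\zeta]].$$
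This is well defined by the first identity in (2).

The form $d\operatorname{Log}P_i-dP_i/P_i$ vanishes to order at least $p-1$ at $o$. A two-form vanishing to that order has period divisible by $\zeta^{(p-1)/2}$. By the second identity in (2), the values of $\Phi$ on $\partial\mathcal C^1_j$ are therefore divisible by $\zeta^{(p-1)/2-j}$.

Restricting hypercohomology classes to the stalk at $o$, we obtain an $\mathcal O_1$-linear map from the stalk of $\mathcal V_{d+r+1}$ at $h=1$ to truncated series. By Lemma 3, killing the torsion costs at most $Cq$ further orders. Thus we have an $\mathcal O_1$-linear map
$$\Phi:V_{h=1}\to\mathbb K[[\zeta]]/(\zeta^T),\qquad T\ge p/2-Cq>N+d+1.$$
It satisfies $\Phi(vs^i)=(-\theta)^iJ$ for $i\le r$, and $\Phi(w\sigma)=\sigma^*\Phi(w)$ for $w\in L$.

Let $\mu$ be the least order of $\Phi(w)$ for $w\in W\cap L$. Since $v\zeta^{d+1}\in W\cap L$, we have $\mu\le N+d+1$. On the stalk of $\Lambda$ the values of $\Phi$ have order at least $N-r$. By (6) it follows that
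$$N-Cq\le\mu\le N+d+1.\tag{7}$$

Choose $w\in W\cap L$ for which $\Phi(w)$ has order $\mu$. By Lemma 4,
$$w\,b(\sigma)\in W\cap L\zeta=(W\cap L)\zeta.$$
Hence $b(\sigma^*)\Phi(w)$ has order greater than $\mu$.

The operator $\sigma^*=-\theta\circ(\zeta/h)$ multiplies the coefficient of $\zeta^\mu$ by $-(\mu+1)$. So $p$ divides $a(\mu+1)+e$ for one of the factors of $b$. But (5) and (7) give $0<a(\mu+1)+e<p$. This contradiction proves Theorem 4. $\square$

## 5. Stabilization of the Bautin ideal

### 5.1 Generic points and their reductions

A system of integer polynomials has *size at most $X$* if the number of variables, the number of polynomials, their degrees and the absolute values of their coefficients are all at most $X$.

Let $Z$ be an affine variety of dimension $g$, irreducible over $\mathbb Q$. A *presentation* of $Z$ consists of:

- an irreducible $\varphi\in\mathbb Z[u_1,\dots,u_g,w]$, monic in $w$;
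- polynomials $A_i\in\mathbb Z[u,w]$ and a non-zero $\Delta\in\mathbb Z[u]$.

We require that $\mathbb Q(Z)=\mathbb Q(u)[w]/(\varphi)$ and that the coordinate functions on $Z$ be the $A_i/\Delta$.

If $(u,w)\in\mathbb F_p^{g+1}$ satisfies $\varphi=0$ and $\Delta\ne0$, we call the point $(A_i/\Delta)_i$ a *reduction* of the generic point. Division by the monic polynomial $\varphi$ shows that an integer polynomial vanishing on $Z$ vanishes at every reduction.

We use two results of constructive algebra.

**(E1)** Every irreducible component of the zero set of a system of size $X$ has a presentation whose size is bounded in terms of $X$ [4].

**(E2)** From generators of an ideal of $\mathbb Q[a]$ one can compute, primitive recursively, its associated primes, a primary decomposition, and an integer $\ell$ such that each primary component contains the $\ell$-th power of its prime [16, 17].

We also need a supply of reductions.

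**Lemma 5.** *Let $\varphi$ be as above, of size $X$. There is $C$, bounded in terms of $X$, with the following property. Call a prime $p$ good if $\varphi(u,\cdot)$ has a root in $\mathbb F_p$ for at least $p^g/C$ points $u\in\mathbb F_p^g$. Then*
$$\sum_{p\le x,\ p\text{ good}}\log p\ge x/C\qquad\text{for all }x\ge C.$$

*Proof.* Let $\varphi_1$ be an absolutely irreducible factor of $\varphi$, monic in $w$. Its coefficients are algebraic integers. They generate a field of degree at most $X$, and their heights and the discriminant of this field are bounded in terms of $X$.

By the effective Noether–Ostrowski theorem, $\varphi_1$ remains absolutely irreducible modulo every prime ideal $\mathfrak p$ of norm greater than $C$. If such a $\mathfrak p$ has degree one, the effective Lang–Weil estimate gives at least $p^g/2$ zeros in $\mathbb F_p^{g+1}$. For both results see [15, Chapter V]. Each $u$ accounts for at most $X$ zeros, so $p$ is good.

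The effective prime ideal theorem [9], with Stark's bound for the exceptional zero [18], gives
$$\sum_{N\mathfrak p\le x}\log N\mathfrak p\ge x/2\qquad\text{for }x\ge C.$$
Prime ideals of degree greater than one contribute $O(X\sqrt x)$ to this sum. At most $X$ prime ideals lie over each $p$. The lemma follows. $\square$

### 5.2 Stabilization at a generic point

**Proposition 2.** *Let $Z\subset\mathcal A$ have a presentation of size $X$. Let $K=\mathbb Q(Z)$, let $a^0\in K^\rho$ be the generic point, and let $\ell\ge1$. There is $C$, bounded in terms of $X+\ell+n+m$, such that for all $N\ge C$,*
$$c_N\in\mathcal I_NK[a]+(a-a^0)^\ell .$$

*Proof.* Put $a=a^0+\varepsilon$, and clear the denominators of $c_N$ and of the generators of $\mathcal I_N$ by Lemma 1. Form a matrix whose rows are the coefficient vectors, in $K[\varepsilon]/(\varepsilon)^\ell$, of these generators multiplied by all monomials in $\varepsilon$ of degree less than $\ell$. Let $r-1$ be its rank, and append the row of $c_N$.

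If the assertion fails, the enlarged matrix has a non-zero minor $\mathcal M(a^0)$ of order $r\le\ell^\rho$. By Lemma 1, the polynomial $\mathcal M\in\mathbb Z[a]$ has degree at most $CN$. The logarithms of the absolute values of its coefficients are at most $CN\log N$. The same bounds hold for the non-zero polynomial
$$\mathcal N(u)=\Delta\cdot\operatorname{Resultant}_w\big(\varphi,\ \Delta^{\deg\mathcal M}\mathcal M(A/\Delta)\big)\in\mathbb Z[u].$$

Let $p$ satisfy (3), with $\ell^\rho$ in place of $\ell$. Let $a^1\in\mathbb F_p^\rho$ be a reduction of $a^0$. All minors of order $r$ of the original matrix vanish on $Z$, so that matrix has rank at most $r-1$ at $a^1$.

Let $R$ be the quotient of $\overline{\mathbb F}_p[\varepsilon]/(\varepsilon)^\ell$ by the generators of $\mathcal I_N$, evaluated at $a^1+\varepsilon$. Proposition 1 shows that $c_N(a^1+\varepsilon)=0$ in $R$. In other words, the appended row is a linear combination of the others at $a^1$. Hence $\mathcal M(a^1)=0$.

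If $p$ is also good, it follows that $\mathcal N$ has at least $p^g/C$ zeros in $\mathbb F_p^g$. A non-zero polynomial of degree at most $CN$ has at most $CNp^{g-1}$ zeros. After enlarging $C$, we conclude that every good prime in the range (3) divides all the coefficients of $\mathcal N$.

Lemma 5 and Chebyshev's bound $\sum_{p\le y}\log p\le2y$ now give
$$\frac{N^{1+1/n}}{C}-CN\le CN\log N.$$
Therefore $N$ is bounded in terms of $X+\ell+n+m$. $\square$

### 5.3 Proof of Theorem 3

*Part 1.* Call an irreducible component of the zero set of $\mathcal I_N$ *superfluous* if some $c_j$ does not vanish on it. Put $N_0=n+m$.

Given $N_i$, apply Lemma 1, (E1), and Proposition 2 with $\ell=1$. We obtain $N_{i+1}$, with $N_i\le N_{i+1}\le\exp_c(N_i)$, having the following property. On every superfluous component for $\mathcal I_{N_i}$, some $c_j$ with $j<N_{i+1}$ is non-zero.

Thus every superfluous component for $\mathcal I_{N_{i+1}}$ is strictly contained in one for $\mathcal I_{N_i}$. After $\rho+1$ steps none is left. Since $\rho=O((n+m)^2)$, this is the required bound.

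*Part 2.* We construct another sequence, again with $N_0=n+m$. Given $N_i$, use (E2) to compute the associated primes of $\mathcal I_{N_i}$ and the exponent $\ell$. Using (E1), choose $N_{i+1}\ge N_i$ exceeding the bound of Proposition 2 for each of these primes and this $\ell$. We claim that the support of $\mathcal I_\infty/\mathcal I_{N_i}$, as long as it is non-empty, drops in dimension at every step.

Let $\mathfrak q$ be a minimal prime of this support. It is an associated prime of $\mathcal I_{N_i}$. Let $K$ be its residue field, and number the coordinates so that $a_1,\dots,a_g$ is a transcendence basis of $K$. The field $K$ is separable over $\mathbb Q(a_1,\dots,a_g)$. So Taylor expansion in the remaining coordinates gives an isomorphism
$$\mathbb Q[a]_{\mathfrak q}/\mathfrak q^\ell\ \cong\ K[\varepsilon_{g+1},\dots,\varepsilon_\rho]/(\varepsilon)^\ell .$$
Apply Proposition 2 to all $N\ge N_{i+1}$ and set $\varepsilon_1=\dots=\varepsilon_g=0$. We obtain
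$$\mathcal I_\infty\subset\mathcal I_{N_{i+1}}+\mathfrak q^\ell\qquad\text{in }\mathbb Q[a]_{\mathfrak q}.$$

In the same local ring, $\mathcal I_\infty\cap\mathfrak q^\ell\subset\mathcal I_{N_i}$. Indeed, $\mathfrak q^\ell$ lies in the $\mathfrak q$-primary component of $\mathcal I_{N_i}$. The ideal $\mathcal I_\infty$ lies in every component whose prime is strictly contained in $\mathfrak q$, because at such a prime it coincides with $\mathcal I_{N_i}$.

Hence $\mathcal I_\infty=\mathcal I_{N_{i+1}}$ at $\mathfrak q$, which proves the claim. So we may take for $B$ the maximum of $N_{\rho+1}$ over the finitely many choices of $k$, $l$ and the $n_i$. It is obtained by iterating a primitive recursive operation $\rho+1$ times, and is therefore primitive recursive. This proves Theorem 3, and with it Theorems 1 and 2. $\square$
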